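\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\W}{{\mathcal W}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\Wr}{{\mathsf w}}

\begin{document}

\title{Late time tails of waves on stationary space-times with arbitrary trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study linear waves on stationary asymptotically flat space-times in three space dimensions, with no assumption on trapping and no local energy decay hypothesis. If there is no ergoregion, we prove that the signal sent by a distant source to a distant observer always decays like $t^{-1}$ and is integrable in time. We then find all the decay exponents which can replace the exponent $3$ of Price's law. Without a horizon the only one is $1$. For black holes every number between $1$ and $3$ occurs, already for a Schwarzschild black hole surrounded by matter which obeys the dominant energy condition. In these examples the exponent is a ratio of two tunneling actions.
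\end{abstract}

\maketitle

\section{Introduction}

This article is about the decay of linear waves on stationary, asymptotically flat space-times whose trapped null geodesics are arbitrary. Price \cite{P} predicted the rate $t^{-3}$ for the Schwarzschild black hole. Tataru \cite{T} proved this rate for a large class of stationary space-times, assuming bounded energy and a weak form of local energy decay. The second assumption fails when light is stably trapped, for instance by a very compact star or by dense matter around a black hole. The only general decay rate known in that situation is logarithmic. We show that a power law nevertheless holds when both the source and the observer are far away, and we determine which powers occur.

Let $\Sigma$ be a connected three dimensional manifold which is the union of a compact set $\Sigma_0$ and an end $\{x\in\R^3:\ r=|x|\ge R_0\}$. We extend $r$ smoothly to $\Sigma_0$, with $1\le r\le R_0$ there, and write $\la t\ra=(1+|t|^2)^{1/2}$. A cutoff is a smooth function with compact support in $\Sigma$, which need not vanish on $\partial\Sigma$. We write $\chi\prec\chi_1$ if $\chi_1=1$ near the support of $\chi$.

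We consider the Cauchy problem
\begin{equation}\label{wave}
\Box_g u=0,\qquad u(0)=u_0,\quad \partial_tu(0)=u_1
\end{equation}
for a smooth Lorentzian metric $g$ on $\R\times\Sigma$ with the following properties, taken from \cite{T}:

(i) $\partial_t$ is a Killing field.

(ii) The slices $t=const$ are space-like.

(iii) On the end $g=m+g_{lr}+g_{sr}$, where $m$ is the Minkowski metric, $g_{lr}$ is spherically symmetric, and for all multi-indices $\alpha$
\[
|\partial^\alpha g_{lr}|\lesssim r^{-1-|\alpha|},\qquad \sum_j\ \sup_{r\approx2^j}\ r^{1+|\alpha|}|\partial^\alpha g_{sr}|<\infty .
\]
There are two cases.

\medskip
{\bf Case A:} $\Sigma$ has no boundary.

{\bf Case B:} $\R\times\partial\Sigma$ is space-like and outgoing, so that no boundary condition is needed. This is the case of a black hole, cut off just behind its horizon.
\medskip

Let $\Omega\subset\Sigma$ be the unbounded component of the set where $\partial_t$ is time-like. We take $R_0$ so large that $\Omega$ contains the end. The retarded time of the normalized coordinates in \cite{T} has the form $t-r^*$, with $r^*=r+O(\log r)$ a function of $r$. For Schwarzschild, $r^*$ is the Regge--Wheeler coordinate near infinity.

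Our results are unconditional for the following class of metrics.

\begin{definition}\label{d:ne}
The metric $g$ has no ergoregion if either $\Omega=\Sigma$, or $\R\times\partial\Omega$ is a future event horizon generated by $\partial_t$, with positive surface gravity, and $\Sigma\setminus\Omega$ is a sufficiently thin collar behind it.
\end{definition}

The upper bounds use only three consequences of this.

\begin{definition}\label{d:adm}
The metric $g$ is admissible if the following hold.

a) The evolution is forward bounded: for compactly supported data,
\begin{equation}\label{bdd}
\|\nabla_{t,x}u(t)\|_{H^k}\le c_k\|\nabla_{t,x}u(0)\|_{H^k},\qquad t\ge0,\quad k\ge0 .
\end{equation}

b) There is a compact set $K\subset\Omega$ such that $P_\tau=e^{-i\tau t}\Box_ge^{i\tau t}$ satisfies
\begin{equation}\label{obs}
\|v\|_{H^{k+1}(\Sigma_0)}\le c_k\la\tau\ra^{N_k}\big(\|P_\tau v\|_{H^k(\Sigma_0)}+\|v\|_{H^{k+1}(K)}\big)
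\end{equation}
for all smooth $v$, all $k\geq 0$ and $\Im\tau\le0$.

c) If $P_0v=0$ and $\nabla v,\ r^{-1}v\in L^2(\Sigma)$, then $v=0$ in $\Omega$.
\end{definition}

Every metric with no ergoregion is admissible (Lemma~\ref{l:adm}). Condition b) expresses the red shift effect. It also holds for a rotating nondegenerate Killing horizon whose ergoregion lies in the neighbourhood where the red shift estimate applies. None of the three conditions restricts the trapping in $\Omega$.

Below, $\|u[0]\|$ stands for $\|u_0\|_{H^{n+1}}+\|u_1\|_{H^n}$ with $n$ large enough. Both $n$ and the implicit constants may depend on the size of the support of the data. Our first result is the following.

\begin{theorem}\label{t:main}
Let $g$ be admissible, for instance any metric with no ergoregion. There is a radius $R_*$ with the following property. If the data in \eqref{wave} are smooth and compactly supported in $\{r\ge R_*\}$, then
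\begin{equation}\label{main}
|u(t,x)|\lesssim\frac{1}{r\,\la t-r^*\ra}\,\|u[0]\|,\qquad r\ge R_*,\quad t\geq 0.
\end{equation}
Moreover, for each compact set $K'\subset\{r\ge R_*\}$,
\begin{equation}\label{l1}
\int_0^\infty\|u(t)\|_{L^\infty(K')}\,dt\lesssim\|u[0]\| .
\end{equation}
For smooth data with arbitrary compact support, \eqref{main} holds with $\la t-r^*\ra$ replaced by $\la t-r^*\ra^{1/2}$.
\end{theorem}

To compare this with Price's law we attach a number to each metric.

\begin{definition}
The tail exponent $p_*(g)$ is the supremum of those $p\le3$ for which there is an $R$ such that every solution with data in $C_c^\infty(\{r>R\})$ is $O(t^{-p})$, locally uniformly in $\{r>R\}$.
\end{definition}

We stop at $3$ because this is the rate produced by the mass alone, see \cite{AAG,H}. Theorem~\ref{t:main} gives $1\le p_*\le3$. In the absence of a horizon there is nothing between the two extremes.

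\begin{theorem}\label{t:dich}
Suppose that $\partial_t$ is time-like everywhere, i.e. $\Omega=\Sigma$. Then the following are equivalent:

(1) $p_*(g)>1$.

(2) For every cutoff $\chi$, the outgoing resolvent $R_\tau$ of $P_\tau$ satisfies a polynomial bound $\|\chi R_\tau\chi\|_{L^2\to L^2}\lesssim\la\tau\ra^N$ on the real axis.

(3) Price's law holds everywhere: for all smooth compactly supported data,
\[
|u(t,x)|\lesssim\frac1{\la t+r\ra\la t-r^*\ra^2}\,\|u[0]\|,\qquad t\geq 0 .
\]
\end{theorem}

Property (2) is the resolvent form of local energy decay with a finite loss of derivatives. Thus the theorem contains a converse to the main result of \cite{T}: a rate $t^{-1-\epsilon}$, observed only far away, already forces such an estimate on the trapped set. Property (2) fails if there are quasimodes with a fixed compact support and error $O(\tau^{-\infty})$, as in the presence of a stable photon sphere \cite{Ra,K}. Then $p_*=1$, so the power in \eqref{main} is sharp.

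Black holes behave differently, because a trapped wave has two exits. Consider
\begin{equation}\label{sph}
g=-\Phi(r)^2ds^2+\Big(1-\frac{2\m(r)}r\Big)^{-1}dr^2+r^2d\omega^2,\qquad r>2M_0>0,
\end{equation}
with $\Phi>0$ and $\m<r/2$ smooth. We assume that $\m=M_0$ and $\Phi^2=c(1-2M_0/r)$ near $r=2M_0$, and that $\m=M$ and $\Phi^2=1-2M/r$ for large $r$. After the usual change of the time coordinate near the horizon, this is a metric with no ergoregion. Define the variable $y\in\R$ and the potential $W(y)$ by
\[
\frac{dr}{dy}=\Phi\Big(1-\frac{2\m}r\Big)^{1/2},\qquad W=\frac{\Phi^2}{r^2}.
\]
We say that $g$ has two barriers if there are $y_1<y_0<y_2$ such that $W$ is nondecreasing on $(-\infty,y_1]$ and $[y_0,y_2]$, nonincreasing on $[y_1,y_0]$ and $[y_2,\infty)$, and the values $E_j=W(y_j)$ satisfy $E_0<E_*:=\min\{E_1,E_2\}$. The tunneling actions toward the horizon and toward infinity are
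\[
S_{in}(E)=\int_{-\infty}^{y_0}(W-E)_+^{1/2}dy,\qquad S_{out}(E)=\int_{y_0}^\infty(W-E)_+^{1/2}dy .
\]

\begin{theorem}\label{t:bh}
If the metric \eqref{sph} has two barriers, then
\[
p_*(g)=\min\{3,\max\{1,\beta\}\},\qquad \beta=\inf_{E_0<E<E_*}\frac{S_{out}(E)}{S_{in}(E)} .
\]
\end{theorem}

Together these results classify the tail exponents.

\begin{corollary}\label{c:class}
Among metrics with no ergoregion, the set of values of $p_*$ is $\{1,3\}$ in Case A and $[1,3]$ in Case B. Each value in $[1,3]$ is taken by a smooth static black hole which satisfies the dominant energy condition and is vacuum outside a spherical shell.
\end{corollary}

Within this class, therefore, an exponent strictly between $1$ and $3$ reveals a horizon. We do not claim that the supremum defining $p_*$ is attained in Theorem~\ref{t:bh}. Nor do we treat general trapping inside an ergoregion.

We now turn to earlier work. The result of \cite{T} was extended to nonstationary metrics by Metcalfe-Tataru-Tohaneanu \cite{MTT}. Leading order asymptotics were obtained by Angelopoulos-Aretakis-Gajic \cite{AAG}, Hintz \cite{H} and Luk-Oh \cite{LO}. All these works start from local energy decay, polynomial resolvent bounds, or some a priori polynomial decay.

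For arbitrary trapping, logarithmic decay of the local energy goes back to Burq \cite{B1}. It was proved for general stationary space-times with bounded energy and a small ergoregion by Moschidis \cite{M}. It cannot be improved near stably trapped rays, see Ralston \cite{Ra} and Keir \cite{K}.

Burq \cite{B2} and Cardoso-Vodev \cite{CV} discovered that the resolvent of a Laplace or Schr\"odinger operator obeys nontrapping bounds when it is cut off far from the trapped set. See also Rodnianski-Tao \cite{RT} and Datchev \cite{D}. In the time domain this gives square integrability in the far region, as in Bony-Petkov \cite{BP} and Datchev-Jin \cite{DJ}, but no pointwise rate. The examples in \cite{DJ} also show that the effects of trapping can reach very far from the trapped set, which is why a large radius $R_*$ appears in our statements.

In the physics literature, computations for fixed multipoles indicate that very compact objects have the same tails as black holes, see Rosato-Pani \cite{RP}. There is no conflict with our results, since the slower tails found here arise only from the sum over all multipoles. A $t^{-1}$ signal produced by many long lived modes was proposed, for nearly extremal Kerr, by Glampedakis-Andersson \cite{GA}.

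Several of our tools are borrowed. The main theorem of \cite{T} is applied to a model for the end. The Carleman estimate of Section~\ref{s:carl} is a Lorentzian version of those in \cite{B2,CV,RT,D}; related estimates are in \cite{M} and in Metcalfe-Sterbenz-Tataru \cite{MST}. Proposition~\ref{p:hs} is close in spirit to Kato's theory of smooth operators \cite{Ka} and to the lifetime matrix of Smith \cite{S}. That a uniform decay rate can improve itself was observed by Morawetz \cite{Mo}.

The paper is organized as follows. Section~\ref{s:res} introduces the resolvent. Section~\ref{s:der} expresses its derivative, which corresponds to multiplication by $t$, quadratically in terms of cutoff resolvents. In Sections~\ref{s:carl} and \ref{s:real} we prove that the propagator from the far region to the interior, and the one back, are square integrable in time in operator norm. Hence $t$ times the propagator between far points is essentially a convolution of two $L^2$ functions. This gives Theorem~\ref{t:main} in Section~\ref{s:point}. In Section~\ref{s:dich} we use conservation of energy to pass from far observations to the interior, and prove Theorem~\ref{t:dich}. The last two sections contain the proofs of Theorem~\ref{t:bh} and of the corollary.

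\section{The resolvent and energy estimates}\label{s:res}

We integrate on $\Sigma$ with respect to $|\det g|^{1/2}dx$. The operator $P_0$ is in divergence form with coefficients $g^{ij}$, and is elliptic in $\Omega$. The difference $P_\tau-P_0$ has order one and is a polynomial in $\tau$. The formal transpose of $P_\tau$ is $P_{-\tau}$.

\begin{lemma}\label{l:adm}
A metric with no ergoregion is admissible.
\end{lemma}

\begin{proof}
The $\partial_t$ energy in $\Omega$ is nonnegative and nonincreasing, and it is coercive away from $\partial\Omega$. Commuting with $\partial_t$ and using the ellipticity of $P_0$, we obtain \eqref{bdd} away from $\partial\Omega$ in $\Omega$. If $\Omega=\Sigma$ this proves a), and b) is trivial.

If there is a horizon we use the red shift estimate of Dafermos-Rodnianski \cite[Section 7]{DR}. It provides a neighbourhood $\mathcal N$ of $\Sigma\setminus\Omega$ and a compact $K\subset\Omega$ such that the energies $\mathcal E_k=\sum_{1\le|\alpha|\le k+1}\|\partial_{t,x}^\alpha u\|^2_{L^2(\mathcal N)}$ of any smooth function satisfy
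\[
\mathcal E_k(t_2)+\int_{t_1}^{t_2}\mathcal E_k\lesssim\mathcal E_k(t_1)+\int_{t_1}^{t_2}\sum_{|\alpha|\le k}\Big(\|\partial_{t,x}^\alpha\Box_gu\|_{L^2(\Sigma_0)}^2+\|\partial_{t,x}^\alpha\nabla_{t,x}u\|^2_{L^2(K)}\Big)dt .
\]
For solutions the last integrand is bounded, and the usual pigeonhole argument gives a). For b), insert $u=e^{i\tau t}v$, let $t_2\to\infty$, enlarge $K$ and use Poincar\'e's inequality.

For c), integration by parts and Cauchy-Schwarz give
\[
\int\chi^2g^{ij}\partial_iv\,\partial_j\bar v\le4\int|v|^2g^{ij}\partial_i\chi\,\partial_j\chi,\qquad\chi\in C_c^\infty(\Omega;\R).
\]
We let $\chi\to1$. Near infinity a standard cutoff contributes $o(1)$, since $r^{-1}v\in L^2$. If $\varrho$ is a defining function of $\partial\Omega$, then $g^{ij}\partial_i\varrho\,\partial_j\varrho=O(\varrho)$, and $v$ has bounded $L^2$ traces on the level sets of $\varrho$. So a logarithmic cutoff between $\varrho=\epsilon^2$ and $\varrho=\epsilon$ contributes $O(|\log\epsilon|^{-1})$. Thus $v$ is constant in $\Omega$, and the constant is zero.
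\end{proof}

From now on $g$ is admissible. Let $U(t)f$ be the solution of $\Box_gu=\delta(t)f$ which vanishes for $t<0$. By \eqref{bdd} and Hardy's inequality,
\begin{equation}\label{Ubd}
\|\nabla_{t,x}U(t)f\|_{H^k}+\|r^{-1}U(t)f\|_{L^2}\lesssim\|f\|_{H^k},\qquad t>0 .
\end{equation}
The resolvent $R=R_\tau=\int_0^\infty e^{-i\tau t}U(t)\,dt$ is holomorphic for $\Im\tau<0$, maps $H^k$ to $H^{k+1}$, and satisfies
\begin{equation}\label{Rbd}
\|\nabla R_\tau f\|_{H^k}+|\tau|\|R_\tau f\|_{H^k}+\|r^{-1}R_\tau f\|_{L^2}\lesssim|\Im\tau|^{-1}\|f\|_{H^k}.
\end{equation}
We have $P_\tau R_\tau=I$. Duhamel's formula for $e^{i\tau t}v$, starting at $t=-\infty$, shows that $R_\tau P_\tau v=v$ for $v\in H^2$.

Inside $\Omega$, derivatives can be exchanged for powers of $\tau$. Let $\chi\prec\chi_1$ be supported in $\Omega$, and let $Q_0$ be a parametrix for $P_0$ whose kernel is supported near the diagonal. Then $I-P_\tau Q_0$ and $I-Q_0P_\tau$ have order $-1$. Finite Neumann series give, for each $n$,
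\begin{equation}\label{ell}
R\chi=Q_1+R\chi_1S_1,\qquad\chi R=Q_2+S_2\chi_1R,
\end{equation}
where $Q_j$ and $S_j$ are compactly supported operators of orders $-2$ and $-n$ which depend polynomially on $\tau$. In the same way,
\begin{equation}\label{ell2}
\|\chi v\|_{H^{s+2}}\lesssim\la\tau\ra^N\big(\|\chi_1P_\tau v\|_{H^s}+\|\chi_1v\|_{H^{-n}}\big).
\end{equation}
Since $P_0$ is uniformly elliptic on the end, \eqref{ell2} also holds if $\chi=\chi_1=1$ near infinity.

\section{The derivative of the resolvent}\label{s:der}

\subsection{Decay classes}

Let $\kappa_N(t)=1_{t>0}\,t^{N-1}e^{-t}/(N-1)!$, so that $\hat\kappa_N=(1+i\tau)^{-N}$. Let $F$ be a holomorphic operator valued function in $\{\Im\tau<0\}$. By a kernel of $F$ we mean a norm continuous function $h$ on $[0,\infty)$ such that $\hat h=(1+i\tau)^{-N}F$ for some $N$. For $p\in\R$ we define
\[
\begin{split}
F\in\W^p&\iff F\text{ has a kernel with }\|h(t)\|\lesssim\la t\ra^{-p},\\
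F\in\HH&\iff F\text{ has a kernel with }\textstyle\int_0^\infty\|h(t)\|^2dt<\infty .
\end{split}
\]
These bounds persist when $N$ is increased. Polynomials in $\tau$ belong to all the classes, and multiplication by them preserves each class. Elementary convolution estimates show that multiplication by $\W^2$ preserves $\HH$, as well as $\W^p$ for $p\le2$, and that
\begin{equation}\label{prod}
\begin{gathered}
\HH\cdot\HH\subset\W^0,\qquad\HH\cdot\W^0\subset\W^{-1/2},\\
\W^p\cdot\W^p\subset\W^{2p-1}\quad(0<p<1),\qquad\W^p\cdot\W^p\subset\W^p\quad(p>1).
\end{gathered}
\end{equation}
If $h$ and $h_1$ are kernels of $F$ and $F'=\partial_\tau F$ with the same $N$, then
\begin{equation}\label{th}
t\,h=ih_1+N\kappa_1*h .
\end{equation}
Hence
\begin{equation}\label{int}
F\in\W^q,\quad F'\in\W^p\quad\Longrightarrow\quad F\in\W^{1+\min\{p,q\}} .
\end{equation}

For cutoffs $a,b$, a statement such as $aRb\in\W^p$ refers to operators from $H^k$ to $H^{k+1}$, for every $k\ge2$. By \eqref{Ubd} we always have $aRb\in\W^0$. The next lemma relates these classes to the Cauchy problem.

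\begin{lemma}\label{l:dict}
Let $p\geq 0$, let $O_1,O_2\subset\Sigma$ be open, and let $a$ and $b$ range over all cutoffs supported in $O_1$ and $O_2$ respectively.

a) If $aRb\in\W^p$, then solutions with data in $C_c^\infty(O_2)$ satisfy $\|au(t)\|_{H^k}\lesssim\la t\ra^{-p}\|u[0]\|$ for every $k$, and so do their time derivatives.

b) Let $O_1,O_2\subset\Omega$. If each $aRb$ belongs to $\W^p$ for one pair of Sobolev spaces, then it does so as a map $H^s\to H^{s+2}$ for every $s\in\R$. This is the case if all solutions with data in $C_c^\infty(O_2)$ are $O(t^{-p})$ locally uniformly in $O_1$.
\end{lemma}

\begin{proof}
a) Let $\theta(t)$ pass from $0$ to $1$ in a short interval $[0,\epsilon]$. Then $f=\Box_g(\theta u)$ belongs to $C_c^\infty(\R\times O_2)$. If $b=1$ on its support and $h$ is a kernel of $aRb$, then
\begin{equation}\label{duh}
a\theta u=h*(1+\partial_t)^Nf .
\end{equation}

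b) The first claim follows from \eqref{ell}. For the second, the uniform boundedness principle on the Fr\'echet space $C^\infty$ gives $\|aU(t)b\|_{H^n\to L^2}\lesssim\la t\ra^{-p}$ for some $n$.
\end{proof}

\subsection{A model for the end}

Fix a large $R_1$, with $K\subset\{r<R_1\}$. On $\R\times\R^3$ let $\tilde g=m+\chi_>(r/R_1)(g-m)$, where $\chi_>$ vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty)$. Objects associated with $\tilde g$ carry a tilde. This metric satisfies (i)--(iii), and it is forward bounded because $\partial_t$ is time-like. It is a long range perturbation of $m$ of size $O(R_1^{-1})$, so it has the local energy decay property by Metcalfe-Tataru \cite{MT}. The higher order versions follow by commuting with $\partial_t$ and using elliptic regularity.

These are the hypotheses of the main theorem of \cite{T}. Its conclusion is that
\begin{equation}\label{tat}
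|\tilde U(t)f(x)|\lesssim\frac{\|f\|_{H^n}}{\la t+r\ra\la t-r^*\ra^2}
\end{equation}
for $n$ large and $f$ supported in a fixed compact set. By Lemma~\ref{l:dict}, for all cutoffs $a,b$ on $\R^3$,
\begin{equation}\label{model}
a\tilde Rb\in\W^3,\qquad a\tilde R'b\in\W^2,
\end{equation}
as maps $H^s\to H^{s+2}$ for all $s$. In particular $a\tilde R'b$ is continuous and polynomially bounded in the closed lower half plane.

The model also propagates local bounds to the whole end.

\begin{lemma}\label{l:cone}
Let $u$ solve \eqref{wave} with data supported in $\{r<\rho\}$, where $\rho\geq R_1$. Suppose that $u$ and $\partial_tu$ are $O(\la t\ra^{-p})$ in $H^k(\{\rho<r<2\rho\})$ for a large $k$. Then for $r\ge2\rho$,
\[
|u|\lesssim r^{-1}\la t-r^*\ra^{-p}\quad\text{if }0\le p\le2,\qquad|u|\lesssim\la t+r\ra^{-1}\la t-r^*\ra^{-2}\quad\text{if }p=3 .
\]
\end{lemma}

\begin{proof}
The function $\chi_>(r/2\rho)u$ solves the model equation with zero data and a source in the annulus. By \eqref{tat} it is bounded by
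\[
\int_0^t\la t-s+r\ra^{-1}\la t-s-r^*\ra^{-2}\la s\ra^{-p}ds .
\]
This is $O(r^{-1}\la t-r^*\ra^{-\min\{p,2\}})$. If $p=3$ and $r^*<t/2$, splitting the integral at $s=t/4$ gives $O(\la t\ra^{-3})$.
\end{proof}

\subsection{The derivative formula}

Let $\eta=\chi_>(r/2R_1)$, and set
\[
B_1=[P_\tau,\eta],\qquad B_2=P_\tau'-\eta P_\tau'\eta .
\]
These are first order operators, polynomial in $\tau$ and supported in $\{r\le2R_1\}$. We fix a cutoff $\chi_0$ which equals $1$ near this set and is supported in $\{r<3R_1\}$.

\begin{proposition}
For all cutoffs $a,b$ and $\Im\tau<0$,
\begin{equation}\label{der}
(aRb)'=\big(a\eta-(aR\chi_0)B_1\big)\,\tilde R'\,\big(\eta b+B_1(\chi_0Rb)\big)-(aR\chi_0)B_2(\chi_0Rb).
\end{equation}
\end{proposition}

\begin{proof}
Since $P_\tau=\tilde P_\tau$ on the support of $\eta$, we have
\[
\eta R=\tilde R(\eta+B_1R),\qquad R\eta=(\eta-RB_1)\tilde R .
\]
Insert these into $R'=-RP'R=-R\eta\tilde P'\eta R-RB_2R$ and use $\tilde R'=-\tilde R\tilde P'\tilde R$.
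\end{proof}

In \eqref{der} the operator $\tilde R'$ is localized on both sides, so \eqref{model} applies to it.

\section{A Carleman estimate near infinity}\label{s:carl}

We write $\sigma=\Re\tau$ and $\D v=|\nabla v|+|\sigma||v|$. The next result holds for both signs of $\Im\tau$, provided that $R_1$ was chosen large enough.

\begin{proposition}\label{p:carl}
Let $\rho\ge R_1$ and $A\ge1$. There is an $L=L(A)$ with the following property. Suppose that $\rho|\sigma|\ge R_1$ and $|\Im\tau|\le|\sigma|$, and that $v\in H^2(\{r>\rho\})$ solves $P_\tau v=0$. Set
\[
I_0=\int_{\rho<r<2\rho}(\D v)^2,\qquad I_\infty=|\Im\tau|\int_{r>\rho}(\D v)^2 .
\]
Then, with $C$ depending only on $g$,
\begin{align}
\int_{3\rho<r<4\rho}(\D v)^2&\le CAe^{-A\rho|\sigma|}I_0+C_{A,\rho}\,e^{C_{A,\rho}|\sigma|}I_\infty,\label{c1}\\
\int_{r>L\rho}r^{-2}(\D v)^2&\le C_{A,\rho}\big(e^{-A\rho|\sigma|}I_0+I_\infty\big).\label{c2}
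\end{align}
\end{proposition}

\begin{proof}
{\bf The weights.} Fix a smooth concave $w_0$ with $w_0(s)=s$ for $s\le1$ and $w_0'(s)=s^{-2}$ for large $s$. Fix a smooth $\theta\geq 0$ which equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. Let $L=C_0A^4$ with $C_0$ large, and for $r\geq\rho$ define
\[
w=L\rho\,w_0\Big(\frac r{L\rho}\Big),\qquad\psi=A\Big(\frac r\rho\Big)^{-1/4}\theta\Big(\frac r{L\rho}\Big)^2,\qquad\phi=|\sigma|\int_\rho^r\psi .
\]
On the support of $\psi$ we have $w=r$. Uniformly in $A$ and $\rho$,
\begin{equation}\label{wts}
\begin{gathered}
0<w'\le\frac wr,\qquad0\le-w''\lesssim\frac w{r^2}\lesssim\frac{w'}\rho,\\
(w\psi^2)'\ge w'\Big(\frac{\psi^2}2-\frac18\Big),\qquad\psi'^2\lesssim\frac{\psi(1+\psi)}{r^2}.
\end{gathered}
\end{equation}
In the last two bounds, the terms containing $\theta'$ are controlled because $AL^{-1/4}$ is small.

{\bf The multiplier identity.} Let $v_1\in C_c^\infty(\{r>\rho\})$ and $Z=e^{i\sigma t+\phi}v_1$. Let $n$ be the gradient of $r$ with respect to $g$, and put $\gamma=g(n,n)=1+O(r^{-1})$ and $Y=n+r^{-1}$. Since $\Box_gr=2/r+O(r^{-2})$,
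\begin{equation}\label{conj}
e^{i\sigma t+\phi}P_\sigma v_1=\Box_gZ+\gamma\phi'^2Z-2\phi'YZ-\big(\gamma\phi''+O(r^{-2}\phi')\big)Z .
\end{equation}
We multiply by $-2w\overline{YZ}$ and take real parts. We write $\equiv$ for equality modulo the divergence of a time independent current, which integrates to zero over $\Sigma$. For a real vector field $X$ and a real function $q$,
\begin{multline*}
-2\Re\big(\Box_gZ\,\overline{(X+q)Z}\big)\\
\equiv2\nabla_\alpha X_\beta\Re(\nabla^\alpha Z\nabla^\beta\bar Z)-(\operatorname{div}X-2q)\nabla^\alpha Z\nabla_\alpha\bar Z-(\Box_gq)|Z|^2 .
\end{multline*}
We take $X=wn$ and $q=w/r$. Then $\operatorname{div}X-2q=\gamma w'+O(w/r^2)$ and $\Box_gq=w''/r+O(w/r^4)$. Since $r^{-1}\le|\sigma|$, the first term in \eqref{conj} contributes
\[
w'\big(|\partial_rZ|^2+\sigma^2|Z|^2\big)+\Big(\frac{2w}r-w'\Big)\frac{|\nabla_\omega Z|^2}{r^2}-\frac{w''}r|Z|^2+O\Big(\frac w{r^2}\Big)(\D Z)^2 .
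\]
The second term contributes
\[
\big(\operatorname{div}(\gamma\phi'^2X)-2q\gamma\phi'^2\big)|Z|^2=\sigma^2\Big(\gamma^2(w\psi^2)'+O\Big(\frac{w\psi^2}{r^2}\Big)\Big)|Z|^2 .
\]
The third gives $4w\phi'|YZ|^2$. By Cauchy-Schwarz and \eqref{wts}, its sum with the fourth is at least $-Cwr^{-2}|\sigma|(1+\psi)|Z|^2$.

By \eqref{wts} the main terms dominate $w'(|\nabla_xZ|^2+\sigma^2(1+\psi^2)|Z|^2)$. The errors are smaller than this by a factor $O(\rho^{-1}+(\rho|\sigma|)^{-1})=O(R_1^{-1})$. Returning to $v_1$, and using $|YZ|\lesssim Ae^\phi\D v_1$, we obtain
\begin{equation}\label{carl}
\int w'e^{2\phi}(\D v_1)^2\lesssim A\int we^{2\phi}|P_\sigma v_1|\,\D v_1 .
\end{equation}
The weights are bounded, so this extends to all $v_1\in H^2$ supported in $\{r\ge\rho\}$.

{\bf The two estimates.} Take $v_1=\chi_>(r/2\rho)v$. Then $\D v_1\lesssim\D v$ and
\[
|P_\sigma v_1|\lesssim\big(|\Im\tau|+\rho^{-1}1_{\{r<2\rho\}}\big)\D v .
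\]
So the right side of \eqref{carl} is at most $CA(e^{2\phi(2\rho)}I_0+L\rho\,e^{2\phi(\infty)}I_\infty)$. To finish, observe that $\phi$ is nondecreasing, that $2\phi(3\rho)-2\phi(2\rho)\ge A\rho|\sigma|$, and that $\phi$ is constant for $r\ge L\rho$.
\end{proof}

In compact regions we use the standard propagation of smallness. Let $\Omega'\Subset\Omega$ be open and connected, let $K'\subset\Omega'$ be compact, and let $O\subset\Omega'$ be open and nonempty. Then for some $0<\vartheta<1$ and all $|\Im\tau|\le1$,
\begin{equation}\label{interp}
\|v\|_{H^1(K')}\le Ce^{C|\tau|}\big(\|P_\tau v\|_{L^2(\Omega')}+\|v\|_{H^1(O)}\big)^\vartheta\|v\|_{H^1(\Omega')}^{1-\vartheta}.
\end{equation}
For $\tau=0$ this is the interpolation inequality of Lebeau-Robbiano \cite{LR}, see also \cite{LL}. The same proof covers general $\tau$. Indeed, if the Carleman parameter $\nu$ is much larger than $\la\tau\ra$, then the semiclassical principal symbol of $\nu^{-2}P_\tau$ is real and close to that of $\nu^{-2}P_0$. H\"ormander's bracket condition is open, so the local Carleman estimates for $P_0$ hold uniformly for $P_\tau$. Optimizing over $\nu\ge C\la\tau\ra$ produces the factor $e^{C|\tau|}$.

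\section{The resolvent on the real axis}\label{s:real}

We first prove a bound of Burq's type.

\begin{proposition}\label{p:exp}
For each cutoff $\chi$ there is an $A_0$ such that
\begin{equation}\label{exp}
\|\chi R_\tau\chi\|_{H^k\to H^{k+1}}\le c_ke^{A_0|\tau|},\qquad-1\le\Im\tau<0,\quad k\ge0 .
\end{equation}
The function $\chi R\chi$ has a $C^1$ extension to the real axis, where \eqref{der} remains valid.
\end{proposition}

\begin{proof}
The last assertion follows from \eqref{exp}, \eqref{der} and \eqref{model}. By \eqref{obs} and \eqref{ell2}, the bound for all $k$ follows from the bound for $k=0$ with one larger cutoff. So we may assume $\chi_0\prec\chi$, and we estimate $M(\tau)=\|\chi R_\tau\chi\|_{L^2\to H^1}$. By \eqref{der}, the derivative of $\chi R\chi$ has norm $O(\la\tau\ra^N(1+M)^2)$. Therefore
\begin{equation}\label{lip}
(1+M)^{-1}\text{ is locally Lipschitz, with constant }O(\la\tau\ra^N).
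\end{equation}

{\bf (a) Frequencies near zero.} By \eqref{lip} it suffices to bound $M(-i\delta)$ as $\delta\to0$. If this fails, there are $\delta_j\to0$ and smooth $f_j\to0$ in $L^2$ such that $v_j=R_{-i\delta_j}\chi f_j$ has $\|\chi v_j\|_{H^1}=1$. The functions $\tilde P_{-i\delta_j}(\eta v_j)$ are bounded in $L^2$ and have a fixed compact support. Pair them with $\eta\bar v_j$ and take real parts. The term linear in $\delta_j$ is skew-adjoint and drops out, and the quadratic term has a favourable sign. With Hardy's inequality, we find that $\nabla v_j$ and $r^{-1}v_j$ are bounded in $L^2$.

By Definition~\ref{d:adm} c), every weak limit of $v_j$ vanishes in $\Omega$. Rellich's theorem and \eqref{ell2} give $v_j\to0$ in $H^1_{loc}(\Omega)$. Then \eqref{obs} gives $\chi v_j\to0$ in $H^1$, a contradiction.

{\bf (b) The other frequencies.} By (a) and \eqref{Rbd}, it remains to consider $|\sigma|\ge\sigma_0\ge|\Im\tau|$ for a fixed small $\sigma_0$. Choose $\rho\ge R_1/\sigma_0$ so that $\chi$ is supported in $\{r<\rho\}$. Let $v=R_\tau\chi f$, with $f$ smooth and $\|f\|_{L^2}=1$, and set
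\[
X=\|v\|_{H^1(r<4\rho)},\qquad X_1=1+\|v\|_{H^1(3\rho<r<4\rho)} .
\]
Apply \eqref{interp} with $K'=K\cup\{R_0\le r\le3\rho\}$, $O=\{3\rho<r<4\rho\}$ and $\Omega'\subset\{r<4\rho\}$. Together with \eqref{obs} it gives $X\lesssim e^{C|\sigma|}(X_1+X_1^\vartheta X^{1-\vartheta})$. Hence
\[
X\le C_1e^{C_1|\sigma|}X_1 .
\]
On the other hand, \eqref{c1} and \eqref{Rbd} give
\[
X_1\le C_2A^{1/2}\la\sigma\ra e^{-A\rho|\sigma|/2}X+C_Ae^{C_A|\sigma|}|\Im\tau|^{-1/2},
\]
with $C_1$ and $C_2$ independent of $A$. For large $A$ the term in $X$ can be absorbed for all $|\sigma|\ge\sigma_0$. Thus
\[
(1+M(\tau))^{-1}\ge c\,e^{-C|\sigma|}|\Im\tau|^{1/2}.
\]
Let $\delta=c'e^{-C'|\sigma|}$, with $c'$ small and $C'$ large. The last bound proves \eqref{exp} for $|\Im\tau|\ge\delta$. At $|\Im\tau|=\delta$ its right side is much larger than $\la\sigma\ra^N\delta$. So \eqref{lip} gives $(1+M)^{-1}\gtrsim\delta$ for $|\Im\tau|\le\delta$ as well.
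\end{proof}

The exponential loss disappears, in an $L^2$ sense, when one of the two cutoffs is far away.

\begin{proposition}\label{p:hs}
There is an $R_2\geq 3R_1$ such that for every cutoff $\zeta$ supported in $\{r>R_2\}$,
\[
\zeta R\chi_0\in\HH,\qquad\chi_0R\zeta\in\HH .
\]
\end{proposition}

\begin{proof}
Let $\rho=3R_1$, and let $A_0$ be the constant in \eqref{exp} for a cutoff which equals $1$ on $\{r\le3\rho\}$. Choose $A$ with $A\rho>2A_0+1$, and set $R_2=L\rho$. We work on the lines $\tau=\sigma-i\delta$, $0<\delta\le1$, with bounds uniform in $\delta$. We use the fact that, on a bounded smooth domain in three dimensions, the embedding $H^{j+2}\subset H^j$ is Hilbert-Schmidt.

{\bf (a) From the interior to the far region.} Let $v=R_\tau\chi_0f$. We use \eqref{c2} and \eqref{exp} if $|\sigma|\ge1$, and \eqref{exp} with a larger cutoff if $|\sigma|\le1$. This gives
\[
\|\zeta v\|_{L^2}^2\lesssim e^{-|\sigma|}\|f\|_{L^2}^2+\delta\|\D v\|_{L^2}^2 .
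\]
By Plancherel's theorem and \eqref{Ubd},
\[
\delta\int\|\D v\|_{L^2}^2d\sigma\lesssim\delta\int_0^\infty e^{-2\delta t}\|\nabla_{t,x}U(t)\chi_0f\|_{L^2}^2dt\lesssim\|f\|_{L^2}^2 .
\]
Letting $\delta\to0$ we obtain $\int_0^\infty\|\zeta U(t)\chi_0f\|_{L^2}^2dt\lesssim\|f\|_{L^2(r<\rho)}^2$. We sum this over an orthonormal basis $f_j$ of $H^2(\{r<\rho\})$. Since $\sum\|f_j\|_{L^2}^2<\infty$, and the Hilbert-Schmidt norm dominates the operator norm,
\[
\int_0^\infty\|\zeta U(t)\chi_0\|_{H^2\to L^2}^2\,dt<\infty .
\]
The second identity in \eqref{ell} improves the target space to $H^{k+1}$ for inputs in $H^k$, $k\geq 2$.

{\bf (b) From the far region to the interior.} Let $e$ be a bounded linear functional on $H^{k+3}(\{r<\rho\})$. Define a distribution $z(t)$ on $\{r>R_1\}$ by
\[
\int z(t)f=e(\chi_0U(t)f),\qquad f\in C_c^\infty(\{r>R_1\}).
\]
By \eqref{Ubd}, $\|z(t)\|_{H^{-k-2}}\lesssim\|e\|$. Its Fourier transform $v=\hat z(\tau)$ satisfies $\int vP_\tau f=e(\chi_0f)$. So $P_{-\tau}v=0$ off the support of $\chi_0$. By \eqref{ell2} and \eqref{exp},
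\[
\|v\|_{H^2(r>\rho)}\lesssim\la\tau\ra^N\|v\|_{H^{-k-2}},\qquad\|v\|_{H^1(\rho<r<2\rho)}\lesssim\la\tau\ra^Ne^{A_0|\tau|}\|e\| .
\]
We now argue as in (a), applying \eqref{c2} with $-\tau$ in place of $\tau$. After increasing $N$,
\[
\la\tau\ra^{-2N}\|\zeta v\|_{L^2}^2\lesssim e^{-|\sigma|}\|e\|^2+\delta\|v\|^2_{H^{-k-2}} .
\]
The integral of the right side in $\sigma$ is $O(\|e\|^2)$. Thus the kernel $h=\kappa_N*\chi_0U\zeta$ satisfies
\[
\int_0^\infty\|e\circ h(t)\|^2_{(L^2)^*}\,dt\lesssim\|e\|^2_{(H^{k+3})^*}.
\]
Summing over an orthonormal basis $e_j$ of $(H^{k+1}(\{r<\rho\}))^*$ shows that $\|h(t)\|_{L^2\to H^{k+1}}$ is square integrable.
\end{proof}

\section{From $L^2$ to pointwise decay}\label{s:point}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $R_*=R_2+1$, and let $\zeta$ be any cutoff supported in $\{r>R_2\}$. Apply \eqref{der} with $a=b=\zeta$. By Proposition~\ref{p:hs} and \eqref{model}, $(\zeta R\zeta)'$ is a sum of two products, each of two elements of $\HH$. Hence it belongs to $\W^0$, and \eqref{int} gives
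\[
\zeta R\zeta\in\W^1 .
\]
Lemmas~\ref{l:dict} and \ref{l:cone} now yield \eqref{main}.

By \eqref{th}, a kernel $h$ of $\zeta R\zeta$ satisfies
\[
t\|h(t)\|\le(h_1*h_2)(t)+C\la t\ra^{-1}
\]
with nonnegative scalar functions $h_1,h_2\in L^2(0,\infty)$. Hilbert's inequality gives
\[
\int_0^\infty\frac{(h_1*h_2)(t)}t\,dt=\int_0^\infty\!\!\int_0^\infty\frac{h_1(s)h_2(s')}{s+s'}\,ds\,ds'\le\pi\|h_1\|_{L^2}\|h_2\|_{L^2}.
\]
So $\|h\|$ is integrable, and \eqref{l1} follows from \eqref{duh}.

Finally, take $a=\zeta$ and an arbitrary cutoff $b$ in \eqref{der}. We get $(\zeta Rb)'\in\W^{-1/2}$ from \eqref{prod}, and so $\zeta Rb\in\W^{1/2}$. The same two lemmas give the last assertion.
\end{proof}

The derivative formula also shows that in the interior any power of decay improves to $t^{-3}$.

\begin{proposition}\label{p:boot}
Let $\chi_0\prec\chi$ and $F=\chi R\chi$.

a) If $F\in\W^p$ for some $p>0$, then $F\in\W^3$.

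b) In all cases, for $\psi\in C_c^\infty(\R)$ the inverse Fourier transform of $\psi F$ is $O(\la t\ra^{-3})$.
\end{proposition}

\begin{proof}
a) If $p<1$, then \eqref{der} and \eqref{prod} give $F'\in\W^{2p-1}$, so $F\in\W^{2p}$ by \eqref{int}. We iterate, decreasing $p$ slightly if $p=1$, until $p>1$. For $1<p\le2$ we get $F'\in\W^p$, so $F\in\W^{p+1}$. Using this twice we reach $\W^3$.

b) Since $F$ is $C^1$ on the real line, the inverse Fourier transform of $\psi F$ is $O(\la t\ra^{-3/4})$ for every $\psi$. Write $(\psi F)'=\psi'F+\psi F'$, use \eqref{der}, and multiply each factor by a frequency cutoff equal to $1$ on the support of $\psi$. For $p>\frac12$ the convolution estimates used in a) hold on the whole line. So the exponent improves successively to $\frac32$, $\frac52$ and $3$.
\end{proof}

\section{Space-times without a horizon}\label{s:dich}

In this section $\Omega=\Sigma$. All the energy in a compact region must then leave through the far region, where it can be observed.

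\begin{lemma}\label{l:flux}
Let $p>\frac12$ and let $b$ be a cutoff. Suppose that $\zeta Rb\in\W^p$ for all cutoffs $\zeta$ supported far enough away. Then for every cutoff $\chi$ we have $\chi Rb\in\W^{p-1/2}$, as a map from $H^2$ to $H^1$.
\end{lemma}

\begin{proof}
Let $\|f\|_{H^2}=1$ and $u=\kappa_N*Ubf$, so that $\Box_gu=\kappa_N(t)bf$. Take $\rho$ large, with $\chi$ supported in $\{r<\rho\}$. If $N$ is large, then $u$ and $\nabla_{t,x}u$ are $O(\la t\ra^{-p})$ in $L^2(\{\rho<r<2\rho\})$. Let $\mathcal E(t)$ be the integral of the $\partial_t$ energy density of $u$ against $1-\chi_>(r/2\rho)$. This density is comparable to $|\nabla_{t,x}u|^2$. The energy identity and \eqref{Ubd} give
\[
|\mathcal E'(t)|\lesssim\la t\ra^{-2p}+\kappa_N(t).
\]

We claim that $\mathcal E(t)\to0$. The functions $u$ and $\partial_tu$ are bounded and uniformly continuous in time, with values in $H^1_{loc}$. So they are uniform limits of their smooth truncations to bounded time frequencies. These truncations tend to zero as $t\to\infty$, by Proposition~\ref{p:exp} and the Riemann-Lebesgue lemma. This proves the claim.

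Integrating from infinity gives $\mathcal E(t)\lesssim\la t\ra^{1-2p}$. Poincar\'e's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dich}]
By Lemma~\ref{l:dict} b), the choice of Sobolev spaces plays no role here. The metric obtained from $g$ by reversing time satisfies the same hypotheses. Its resolvent inverts $P_{-\tau}$, so it is the transpose $R^T$.

Assume (1). Then for some $p>1$ we have $\zeta R\zeta\in\W^p$ for all cutoffs $\zeta$ supported far enough away. We apply Lemma~\ref{l:flux}, transpose, apply the lemma to the reversed metric, and transpose again. For all cutoffs $\chi$ this gives, in turn,
\[
\chi R\zeta\in\W^{p-\frac12},\qquad\zeta R^T\chi\in\W^{p-\frac12},\qquad\chi R^T\chi\in\W^{p-1},\qquad\chi R\chi\in\W^{p-1}.
\]
By Proposition~\ref{p:boot} a), $\chi R\chi\in\W^3$. This implies (2), and by Lemmas~\ref{l:dict} and \ref{l:cone} it implies (3).

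Clearly (3) implies (1). If (2) holds, then by \eqref{ell} and \eqref{der} both $\chi R\chi$ and its derivative are polynomially bounded on the real line. Hence $\chi R\chi\in\W^1$. Proposition~\ref{p:boot} a) again gives $\chi R\chi\in\W^3$, and (3) follows.
\end{proof}

\section{Black holes with two barriers}\label{s:bh}

Here we prove Theorem~\ref{t:bh}. We take $t=s$ in the far region. On spherical harmonics of degree $\ell$, the function $ru$ solves the one dimensional wave equation for
\[
H_\ell=-\partial_y^2+V_\ell,\qquad V_\ell=\ell(\ell+1)W+r^{-1}\partial_y^2r .
\]
Between far points, $R_\tau$ is therefore given, up to fixed smooth factors, by the kernels $G(y,y';\tau)$ of $(H_\ell-\tau^2)^{-1}$. Bounded frequencies are covered by Proposition~\ref{p:boot} b), and negative frequencies by complex conjugation. So we consider real $\tau\ge1$. Then
\[
G(y,y';\tau)=\frac{u_-(y)u_+(y')}{\Wr}\quad(y\le y'),\qquad\Wr=u_-'u_+-u_-u_+',
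\]
where $u_\pm$ are the solutions of $H_\ell u=\tau^2u$ with $u_\pm\sim e^{\mp i\tau y}$ as $y\to\pm\infty$. In this section primes on functions denote derivatives in $y$.

\subsection{Bounds for the Green function}

We have $|r^{-1}\partial_y^2r|\le c_0W$ for some $c_0$. With $\mu^2=\ell(\ell+1)-c_0$, the equation reads
\begin{equation}\label{ode}
u''=(q+W_1)u,\qquad q=\mu^2W-\tau^2,\qquad0\le W_1\lesssim\la y\ra^{-2}.
\end{equation}
Let
\[
\lambda=2+\ell+\tau,\qquad d(a,b)=\Big|\int_a^bq_+^{1/2}\,dy\Big|,\qquad[u](y)=|u(y)|+|u'(y)| .
\]
Powers of $\lambda$ are harmless for smooth data, so crude estimates will suffice.

\begin{lemma}\label{l:ode}
a) Every solution of \eqref{ode} satisfies $[u](b)\le\lambda^Ce^{d(a,b)}[u](a)$ for all $a,b$.

b) If $q\ge0$ between $a$ and $b$, and $u(a)=0$, then $|u|$ increases from $a$ to $b$ and $[u](b)\ge\lambda^{-C}e^{d(a,b)}|u'(a)|$.

c) For $y$ in a fixed compact set, $[\partial_\tau^ku_\pm](y)\le\lambda^{C_k}e^{d(y,\pm\infty)}$. For $k=0$ this holds for all $y$.

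d) If $q\ge0$ on $[a,b]$, then
\[
|u_+(a)|\ge\lambda^{-C}e^{d(a,b)-d(b,\infty)},\qquad|\Wr|\ge\lambda^{-C}e^{d(a,b)-d(b,\infty)-d(-\infty,a)} .
\]
\end{lemma}

\begin{proof}
Let $\varkappa=(|q|+\la y\ra^{-2})^{1/2}$ and $\varepsilon(y)=\varkappa^{-1}(\la y\ra^{-2}+|\varkappa'|)$. We claim that $\int_\R\varepsilon\lesssim\log\lambda$. For $|y|\ge C\lambda$ we have $|q|\ge\frac12$ and $q$ has bounded variation, so this region contributes $O(1)$. For $|y|\le C\lambda$,
\[
\varepsilon\lesssim\la y\ra^{-1}+\frac{|q'|}{|q|+\lambda^{-2}} .
\]
Since $|q|\lesssim\lambda^2$ and $q$ is monotone on each of four intervals, the claim follows.

a) The quantity $J=|u'|^2+\varkappa^2|u|^2$ satisfies $|J'|\le(2q_+^{1/2}+C\varepsilon)J$.

b) We may assume $a<b$ and $u'(a)=1$. Then $u,u'\ge0$ on $[a,b]$, and $J_1=u'+\varkappa u$ satisfies $J_1'\ge(q^{1/2}-\varepsilon)J_1$.

c) The case $k=0$ follows from a). For $k\geq 1$ we consider $u_+$; the other case is the same. The function $\tilde u(\xi)=u_+(\xi/\tau)$ solves
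\[
\tilde u(\xi)=e^{-i\xi}+\int_\xi^\infty\sin(\xi_1-\xi)\,\tau^{-2}V_\ell(\xi_1/\tau)\,\tilde u(\xi_1)\,d\xi_1 .
\]
Since $|\partial_y^jV_\ell|\lesssim\lambda^2\la y\ra^{-2-j}$, all $\tau$ derivatives of $\tau^{-2}V_\ell(\xi/\tau)$ are $O(\lambda^2\xi^{-2})$. Hence all $\tau$ derivatives of $\tilde u$ and $\partial_\xi\tilde u$ are bounded for $\xi\ge\lambda^2$. Using the equation for higher $\xi$ derivatives, we get $[\partial_\tau^ku_+]\le\lambda^{C_k}$ at $y=\lambda^2$. From there we differentiate \eqref{ode} in $\tau$ and use variation of constants, part a), and the additivity of $d$.

d) Let $u$ be the real solution with $u(a)=0$ and $u'(a)=1$. The Wronskian of $u_+$ and $\bar u_+$ has modulus $2\tau$, so $u=\Re(cu_+)$ with $|c|=|u_+(a)|/\tau$. Comparing b) and c) at the point $b$ gives the first bound. Next write $u_+=c_1\bar u_-+c_2u_-$. Then $|c_1|=|\Wr|/2\tau$, and conservation of $\Im(\bar u_+u_+')$ gives $|c_1|^2-|c_2|^2=1$. Hence $|\Wr|\ge\tau|u_+(a)|/|u_-(a)|$, which gives the second bound.
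\end{proof}

The last argument also shows that $|\Wr|\ge2\tau$ always. The set $\{q\ge0\}$ has at most two components, and it has two exactly when $\mu^2>0$ and $E=\tau^2/\mu^2\in(E_0,E_*]$. In that case we define
\[
\Lambda=\exp\big(2\mu\min\{S_{in}(E),S_{out}(E)\}\big),
\]
and otherwise $\Lambda=1$. Apply d) to the component with the larger action. It gives $|\Wr|\ge\lambda^{-C}\Lambda^{-1}e^{d(-\infty,\infty)}$. By c), the $\tau$ derivatives of both $\Wr$ and the numerator of $G$ are at most $\lambda^{C_k}e^{d(-\infty,\infty)}$. Hence, for $y,y'$ in a compact set,
\begin{equation}\label{Gk}
|\partial_\tau^kG(y,y';\tau)|\le\lambda^{C_k}\Lambda^{k+1}.
\end{equation}

\subsection{Passing through the outer barrier}

By a window we mean an interval $I\subset[1,\infty)$ of frequencies, of length comparable to $\lambda^{-1}$. A function on $I$ is called tame if its $k$-th derivative is $O(\lambda^{C_k})$ for every $k\geq 0$. The inverse Fourier transform of a tame function supported in $I$ is $O(\lambda^{C_k}\la t\ra^{-k})$ for every $k$.

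Fix $y_*>y_2$ so that $W<E_0/2$ on $[y_*,\infty)$. Suppose that $\ell$ is large and that $\tau^2\ge\mu^2E_0/2$ on $I$. Then $\{q\ge0\}$ lies in a fixed compact set to the left of $y_*$. Since $\tau^2$ varies by $O(1)$ on $I$, so does each distance $d$.

Suppose also that $b\ge y_0$ is a point with $q(b)\ge0$ for all $\tau\in I$. Then $\{q\ge0\}\cap[b,\infty)$ is an interval starting at $b$. Let $D$ be the value of $d(b,\infty)$ at some point of $I$. Let $u_b$ be the solution with $u_b(b)=0$ and $u_b'(b)=1$, and set $\Theta=u_+/u_+(b)$. Expanding $u_-$ in terms of $u_b$ and $u_+$, we find
\begin{equation}\label{split}
G(y,y')=u_b(y)\Theta(y')+\Theta(y)\Theta(y')G(b,b),\qquad b\le y\le y' .
\end{equation}
For $y$ in a compact subset of $[y_*,\infty)$, Lemma~\ref{l:ode} shows that
\begin{equation}\label{tame}
e^{-D}u_b(y),\qquad e^D\Theta(y),\qquad e^{-D}\Theta(y)^{-1}\qquad\text{are tame.}
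\end{equation}
For $u_b$ we use variation of constants as in c). For the last function we also use $|u_+||u_+'|\ge\tau$.

Finally, for every tame $\psi$ supported in $I$,
\begin{equation}\label{bb}
\big|\mathcal F^{-1}\big(\psi\,G(b,b)\big)(t)\big|\le\lambda^C,\qquad t\in\R .
\end{equation}
Indeed, $V_\ell\ge0$, so the spectral theorem gives $G(b,b;\tau)=\int_0^\infty(\xi^2-\tau^2)^{-1}d\nu(\xi)$ for $\Im\tau<0$, with $\nu\ge0$ and $G(b,b;-i)\le\frac12$. Therefore
\[
G(b,b;\tau)=G(b,b;-i)+\frac{1+\tau^2}{i\tau}\hat h(\tau),\qquad h(t)=1_{t>0}\int_0^\infty\frac{\cos\xi t}{1+\xi^2}\,d\nu(\xi),
\]
and $|h|\le\frac12$.

\subsection{The decay estimate}

We show that $p_*\ge\min\{3,\max\{1,\beta\}\}$. By Theorem~\ref{t:main} we may assume $\beta>1$. Let $1<p<\min\{3,\beta\}$. It suffices to prove, for every $\ell$, every window $I$ and every tame $\psi$ supported in $I$, that
\begin{equation}\label{goal}
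|h_I(t)|\le\lambda^C\la t\ra^{-p},\qquad h_I=\mathcal F^{-1}\big(\psi\,G(y,y')\big),
\end{equation}
locally uniformly for $y,y'\ge y_*$. Indeed, write the solution in terms of a smooth compactly supported source, as in \eqref{duh}, and use a partition of unity by windows. Time and angular derivatives of the source gain any power of $\lambda^{-1}$, so we can sum over the windows and the spherical harmonics.

If $\Lambda=O(1)$ on $I$, then \eqref{goal} follows from \eqref{Gk}. So we may assume that $\ell$ is large and that $\tau^2/\mu^2=E\in(E_0,E_*]$ at some point of $I$. Put $\Lambda_I=e^{2\mu S_{in}(E)}$. Then $\Lambda\lesssim\Lambda_I$ on $I$, and \eqref{Gk} gives
\begin{equation}\label{late}
|h_I(t)|\le\lambda^{C_k}\Lambda_I^{k+1}\la t\ra^{-k},\qquad k\ge0 .
\end{equation}
Let $b$ be the first point of $[y_0,\infty)$ at which $q\ge0$ for $\tau=\max I$. If there is no such point then $\mu S_{out}(E)=O(1)$, and again $\Lambda=O(1)$. Otherwise $D=\mu S_{out}(E)+O(1)$, so $e^{-2D}\lesssim\Lambda_I^{-\beta}$. From \eqref{split}, \eqref{tame} and \eqref{bb} we get
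\begin{equation}\label{early}
|h_I(t)|\le\lambda^C\big(\la t\ra^{-3}+\Lambda_I^{-\beta}\big).
\end{equation}
If $\la t\ra^p\le\Lambda_I^\beta$, then \eqref{early} gives \eqref{goal}. If not, \eqref{late} bounds $h_I$ by $\lambda^{C_k}\la t\ra^{(k+1)p/\beta-k}$. Since $p<\beta$, this gives \eqref{goal} for large $k$.

\subsection{Sharpness}

Suppose that the property defining $p_*$ holds for some $p\in(1,3]$. Fix $E\in(E_0,E_*)$, and let $S=\min\{S_{in}(E),S_{out}(E)\}$. We will show that
\begin{equation}\label{sharp}
p\le S_{out}(E)/S .
\end{equation}
Taking the infimum over $E$ then gives $p\le\max\{1,\beta\}$, which completes the proof of Theorem~\ref{t:bh}.

Given $\epsilon>0$, choose $c_-<b_-<y_0<b<c_+$ so that $W>E$ on $[c_-,b_-]\cup[b,c_+]$, and so that the integral of $(W-E)_+^{1/2}$ outside these two intervals is less than $\epsilon$. As $\ell\to\infty$, the Dirichlet problem for $H_\ell$ on $[c_-,c_+]$ has an eigenvalue $\tau^2=\mu^2(E+o(1))$. To see this, test with $e^{i\mu(E-E_0)^{1/2}y}$ times a bump of width $\mu^{-1/2}$ at $y_0$. We estimate $G(b,b;\tau)$ at this frequency from both sides. Note that $\lambda\approx\mu$.

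{\bf A lower bound.} Let $\varphi$ be the eigenfunction, with $[\varphi](b)=1$. By Lemma~\ref{l:ode} a) and b),
\[
|\varphi'(c_\pm)|\le e^{-\mu(S-C\epsilon)}
\]
for large $\ell$. On $[b,c_+]$ we have $|\varphi|\le|\varphi(b)|$, so $|\varphi''|\lesssim\lambda^2|\varphi(b)|$. It follows that $|\varphi'(b)|\lesssim\lambda^2|\varphi(b)|$, and so $|\varphi(b)|\gtrsim\lambda^{-2}$.

The function $G(b,\cdot)$ equals $a_+u_+$ to the right of $b$ and $a_-u_-$ to the left of $b$. Conservation of the current, with the jump of the derivative at $b$, gives
\[
\tau(|a_+|^2+|a_-|^2)=|\Im G(b,b)| .
\]
So $|G(b,c_\pm)|\le e^{C\epsilon\mu}|G(b,b)|^{1/2}$, by Lemma~\ref{l:ode} c). Green's formula on $[c_-,c_+]$ gives $|\varphi(b)|\le\sum_\pm|G(b,c_\pm)||\varphi'(c_\pm)|$. We conclude that
\begin{equation}\label{low}
|G(b,b;\tau)|\ge e^{2\mu(S-C\epsilon)} .
\end{equation}

{\bf An upper bound.} Let $\psi$ be a tame bump on a window around $\tau$, with $\psi(\tau)=1$. By Lemma~\ref{l:dict} b), $\zeta R\zeta\in\W^p$ as a map $H^{-1}\to H^1$, for all cutoffs $\zeta$ supported far enough away. We test this on a spherical harmonic carried by a fixed far sphere, with coordinate $y\geq y_*$. This shows that the inverse Fourier transform of $\psi G(y,y)$ is $O(\lambda^C\la t\ra^{-p})$. Now solve \eqref{split} for $G(b,b)$ and use \eqref{tame}. Together with \eqref{bb} this gives
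\[
\big|\mathcal F^{-1}\big(\psi\,G(b,b)\big)(t)\big|\le\lambda^C\min\{1,e^{2D}\la t\ra^{-p}\}.
\]
Since $p>1$ we can integrate in $t$, and we find $|G(b,b;\tau)|\le\lambda^Ce^{2D/p}$. Here $D\le\mu(S_{out}(E)+o(1))$. Comparing with \eqref{low}, and letting first $\ell\to\infty$ and then $\epsilon\to0$, we obtain \eqref{sharp}.

\section{Conclusion}

It remains to prove Corollary~\ref{c:class}. By Theorem~\ref{t:main} we always have $p_*\in[1,3]$. In Case A, Theorem~\ref{t:dich} leaves only the values $1$ and $3$. Minkowski space has $p_*=3$, and the metrics with a stable photon sphere mentioned in the introduction have $p_*=1$.

For Case B we use matter with no radial pressure, as in Einstein's clusters \cite{E}. In \eqref{sph} let $z=\m/r$ and $\xi=\log r$, and determine $\Phi$ by
\[
\partial_\xi\log\Phi=\frac z{1-2z},\qquad\Phi(\infty)=1 .
\]
Einstein's equations then give the energy density $\varrho=\partial_r\m/(4\pi r^2)$, zero radial pressure, and the tangential pressure $\varrho z/(2-4z)$. So the dominant energy condition holds if $\partial_\xi z\ge-z$, and if $z\le\frac25$ wherever this inequality is strict. We also have
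\begin{equation}\label{Wz}
\partial_\xi\log W=\frac{2(3z-1)}{1-2z},\qquad(W-E)_+^{1/2}dy=\Big(1-\frac EW\Big)_+^{1/2}\frac{d\xi}{(1-2z)^{1/2}} .
\end{equation}

Choose a smooth $z>0$ with $\partial_\xi z\ge-z$ as follows. Starting from the horizon, $z=M_0e^{-\xi}$ until it has decreased to $\frac38$, and afterwards $z\le\frac38$. It decreases to $\frac13$ and is constant on an interval $J_1$. Then it dips below $\frac13$, rises above $\frac13$, and returns to $\frac13$, where it is constant on an interval $J_2$. Finally it decreases, and equals $Me^{-\xi}$ for large $\xi$. By \eqref{Wz} the metric has two barriers, with $W=E_1$ on $J_1$ and $W=E_2$ on $J_2$. We make the dip so small that $E_1<E_2$.

Now lengthen $J_1$ and $J_2$ by amounts $a_1,a_2\ge0$, translating the rest of the profile. This preserves the energy condition. Away from the inserted intervals it changes $W$ only by translations and a common constant factor, which does not affect $\beta$. Dividing out this factor, we find from \eqref{Wz} that the new actions are
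\[
S_{in}(E)+\sqrt3\,a_1\Big(1-\frac E{E_1}\Big)^{1/2},\qquad S_{out}(E)+\sqrt3\,a_2\Big(1-\frac E{E_2}\Big)^{1/2}.
\]
The number $1/\beta$ is the maximum of the first divided by the second over $[E_0,E_1]$. The second is positive on this interval, so $\beta$ depends continuously on $(a_1,a_2)$. It tends to $0$ as $a_1\to\infty$ with $a_2=0$, and to $\infty$ as $a_2\to\infty$ with $a_1=0$. Thus $\beta$ takes every positive value, and by Theorem~\ref{t:bh} the exponent $p_*$ takes every value in $[1,3]$. \qed

\end{document}
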